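# The wave equation with an obstacle has global weak solutions in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the undamped wave equation with an interior obstacle has a global weak solution for all finite-energy data, in every space dimension. The reaction of the obstacle is a measure carried by the contact set. More generally, we solve
$$u_{tt}-\Delta u+N_{C(t,x)}(u)+\partial F(u)\ni f(t,x,u)$$
for vector-valued $u$, Lipschitz moving convex sets $C(t,x)$, and singular convex potentials $F$. The main step is a weak upper semicontinuity theorem for the action. It rests on two facts: a positive Lagrangian makes the stress–energy tensor positive definite, and the conservation laws prevent such a tensor from concentrating.

## 1. Introduction

Adly, Hantoute and Nguyen [2] reduce the first-order inclusion $\dot x\in f(x)-N_C(x)$ in a Hilbert space to the theory of maximal monotone operators. They close by asking about moving sets and second-order systems. At second order in infinite dimensions there is no such theory to reduce to, even for a fixed convex set. The basic example is a membrane vibrating above a rigid obstacle $\psi$:
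$$u\ge\psi,\qquad \mu:=u_{tt}-\Delta u-f\ge0,\qquad \mu=0\ \text{ on }\{u>\psi\},\tag{1.1}$$
posed in $(0,T)\times\Omega$ with $\Omega\subset\mathbb R^d$. The last condition, complementarity, says that the obstacle acts only where it is touched.

### Previous results

* **Finitely many degrees of freedom.** Schatzman [22] solved $\ddot u+\partial\varphi(u)\ni f$ in $\mathbb R^N$.
* **The string, $d=1$.** The theory starts with Amerio and Prouse [3]. Schatzman [23] obtained unique energy-conserving solutions for concave obstacles. See also [4, 14, 18], and Maruo [21], whose abstract theorem requires additional hypotheses.
* **Constraints on the boundary only.** These were treated by Lebeau and Schatzman [20] and by Kim [19].
* **Strong damping.** With an added term $-\Delta u_t$, which makes the velocities compact, existence was proved by Jarušek, Málek, Nečas and Šverák [17] and by Bonetti, Rocca, Scala and Schimperna [7].
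* **No damping, $d\ge2$.** Bonafini, Novaga and Orlandi [6] construct functions satisfying the first two conditions of (1.1) and an energy inequality; see also [5]. Their notion of solution omits complementarity. Campos and Rodrigues [10] obtain "very weak" solutions in the inviscid limit.

To my knowledge, existence for the full problem (1.1) was open for every $d\ge2$, even for a flat obstacle. We prove it here for all $d$.

### The difficulty and the method

Penalized solutions $u_k$ are bounded in $H^1$, and their reactions $\mu_k$ are locally bounded in $L^1$. If $d=1$, then $u_k$ converges locally uniformly and complementarity passes to the limit. If $d\ge2$, then $u_k$ might reach the obstacle along many thin spikes that disappear in the limit and leave a force behind, like the "strange term" of Cioranescu and Murat [11].

Such a force would require the Lagrangian density to concentrate with a positive sign. We exclude this using the conservation of energy and momentum.

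The relevant principle is that a divergence-free matrix field cannot concentrate along invertible matrices. It goes back to De Philippis and Rindler [13], Serre [24], and Bouchitté's vanishing mass conjecture [8]. Gennaioli and Rindler [15] recently proved that conjecture using the heat flow. Lemma 4 below is a version of this principle, with a short direct proof. The new results are its consequence for the action (Theorem 3) and the existence theorems.

## 2. Results

Let $d,N\ge1$, let $T>0$, and let $\Omega\subset\mathbb R^d$ be any open set. Write $n=d+1$, $z=(t,x)=(z_0,\dots,z_d)$ and $U=(0,T)\times\Omega$. Let $\partial u$ denote the space-time gradient, and put
$$\Box=\partial_t^2-\Delta,\qquad Q(u,w)=u_t\cdot w_t-\nabla u:\nabla w,\qquad Q(u)=Q(u,u),$$
$$\mathcal V=H^1(0,T;L^2(\Omega;\mathbb R^N))\cap L^2(0,T;H^1_0(\Omega;\mathbb R^N)).$$
We consider
$$\Box u+\partial_yW(z,u)\ni f(z,u),\qquad u(0)=u_0,\quad u_t(0)=u_1,\tag{2.1}$$
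with Dirichlet boundary conditions. Here $W(z,y)=I_{C(z)}(y)+F(y)$, and $I_C$ equals $0$ on $C$ and $+\infty$ elsewhere. We assume the following.

**(A1)** The sets $C(z)\subset\mathbb R^N$, $z\in[0,T]\times\Omega$, are closed and convex. The map $z\mapsto C(z)$ is $L$-Lipschitz for the Hausdorff distance.

**(A2)** The function $F:\mathbb R^N\to[0,\infty]$ is convex and lower semicontinuous, with $F(0)=0$. The set $D=\operatorname{int}\operatorname{dom}F$ meets $\operatorname{int}C(z)$ for every $z$. For each compact $K\subset D$ there is $c_K$ such that
$$2F(y)\le p\cdot(y-v)+c_K(1+|y|^2)\qquad\text{for all }v\in K,\ y\in\mathbb R^N,\ p\in\partial F(y).\tag{2.2}$$

**(A3)** The function $f(z,y)$ is measurable in $z$ and uniformly Lipschitz in $y$, with $f(\cdot,0)\in L^2(U)$. The data satisfy $u_0\in H^1_0$, $u_1\in L^2$ and
$$\mathcal E_0:=\int_\Omega\tfrac12|u_1|^2+\tfrac12|\nabla u_0|^2+W(0,x,u_0)\,dx<\infty.$$

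**(A4)** If $C$ depends on $t$, then $\Omega$ is bounded, and there are $r_0>0$ and a Lipschitz function $b\in\mathcal V$ such that $\overline B(b(z),r_0)\subset C(z)$ and $F(b)$ is bounded.

Condition (2.2) is a mild restriction on $F$ at infinity.

* It holds for $F=0$, and whenever $\operatorname{dom}F$ is bounded, because $2F(y)\le p\cdot(y-v)+2F(\frac{y+v}2)$.
* It holds for finite $F$ satisfying $p\cdot y\ge qF(y)-c(1+|y|^2)$ for some $q>2$, with no upper bound on the growth. Indeed, $p\cdot v\le\theta\,p\cdot y+\theta F(v/\theta)$ with $\theta=1-2/q$.

**Definition.** A *weak solution* of (2.1) is a function $u\in L^\infty(0,T;H^1_0)\cap W^{1,\infty}(0,T;L^2)$ with $u(0)=u_0$ and $W(\cdot,u)\in L^1(U)$ such that
$$\Xi(w):=\int_U\big[Q(u,w)+f(z,u)\cdot w\big]+\int_\Omega u_1\cdot w(0)\ \le\ \int_U\big[W(z,u+w)-W(z,u)\big]\tag{2.3}$$
for all $w\in\mathcal V$ with $w(T)=0$.

This is the usual variational inequality: the reaction $f-\Box u$ is a subgradient of $\int_U W$ at $u$. We write $\tilde u(z)$ for the Lebesgue value of $u$ at $z$.

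**Theorem 1.** *Assume (A1)–(A4). Then (2.1) has a weak solution $u$ with the following properties.*

1. *The reaction $\xi=f(\cdot,u)-\Box u$ is a Radon measure on $U$, and $\tilde u$ exists $|\xi|$-almost everywhere. If $\xi=\xi^a\,dz+\nu\,|\xi^s|$ is its Lebesgue decomposition, then*
$$\xi^a\in\partial_yW(z,u)\quad\text{a.e.},\qquad \nu\in N_{C(z)\cap\overline D}(\tilde u(z))\quad|\xi^s|\text{-a.e.}$$
2. *Suppose that $C$ does not depend on $t$, and that either $\Omega$ is bounded or $f$ does not depend on $y$. Then for a.e. $t$,*
$$\int_\Omega\Big[\tfrac12|\partial u|^2+F(u)\Big](t)\,dx\le\mathcal E_0+\int_0^t\!\!\int_\Omega f\cdot u_t .$$

**Corollary.** *Let $d\ge1$, let $\psi:\Omega\to\mathbb R$ be Lipschitz, and let $f\in L^2(U)$, $u_1\in L^2$ and $u_0\in H^1_0$ with $u_0\ge\psi$. Then (1.1) has a finite-energy weak solution with these data. The reaction $\mu$ is a nonnegative Radon measure, and $\mu(\{\tilde u>\psi\})=0$.*

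This is the case $N=1$, $F=0$, $C=[\psi,\infty)$. Theorem 1 also covers two obstacles, moving obstacles, and the Dirichlet problem of [7] with the damping removed.

In the physical dimensions, a second argument removes all regularity assumptions on a single obstacle.

**Theorem 2.** *Let $d\le3$, $N=1$, $F=0$ and $C(x)=\{y\in\mathbb R:y\ge\psi(x)\}$, where $\psi:\Omega\to[-\infty,\infty)$ is merely measurable. Assume (A3). Then (2.1) has a weak solution, and it satisfies part 2 of Theorem 1.*

We now state the compactness result behind Theorem 1. Let $\eta=\operatorname{diag}(-1,1,\dots,1)$. Given $u_k\in H^1(U;\mathbb R^N)$ and a function $W_k\ge0$ on $U$, define the Lagrangian and the stress–energy tensor by
$$P_k=\tfrac12Q(u_k)-W_k,\qquad S_k=M_k+P_k\,\eta,\qquad (M_k)_{ij}=\eta_{ii}\eta_{jj}\,\partial_iu_k\cdot\partial_ju_k .$$
Put $e_k=|\partial u_k|^2+W_k$. We call measurable sets $E_k\subset U$ *concentration sets* if $|E_k|\to0$ and $e_k\mathbf 1_{U\setminus E_k}$ is equi-integrable.

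If $e_k$ is bounded in $L^1$, such sets exist along a subsequence. Indeed, we may assume that $m_j=\lim_k\int_{\{e_k>j\}}e_k$ exists for each $j\in\mathbb N$. Take $E_k=\{e_k>j_k\}$, where $j_k\to\infty$ so slowly that $\int_{E_k}e_k\to\inf_jm_j$.

**Theorem 3 (upper semicontinuity of the action).** *Let $u_k\rightharpoonup u$ in $H^1(U;\mathbb R^N)$, and let $W_k\ge0$ be bounded in $L^1(U)$. Suppose that $\Box u_k$ and $\operatorname{div}S_k$ are bounded in $L^1_{\rm loc}(U)$. Let $E_k$ be concentration sets. Then for all $0\le\varphi\in C_c^\infty(U)$,*
$$\lim_k\int_{U\setminus E_k}\varphi\,Q(u_k)=\int_U\varphi\,Q(u),\tag{2.4}$$
$$\limsup_k\int_{E_k}\varphi\,\big(Q(u_k)-2W_k\big)\le0 .\tag{2.5}$$

Here and below, the divergence is taken row by row in all $n$ variables.

## 3. A non-concentration lemma

Let $\mathbb T=\mathbb R^n/\mathbb Z^n$. The proof below uses the heat-flow Bellman function method (see [26]). It also uses the idea of Stein and Weiss [25] that a first-order system can control the derivative of $|V|$ by the derivative of the direction of $V$.

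**Lemma 4.** *Let $\Gamma\subset\mathbb R^m$ be a closed convex cone, and let $\mathcal L_0,\dots,\mathcal L_d:\mathbb R^m\to\mathbb R^n$ be linear. Let $\ell$ be a linear form with $|\ell(V)|\le|V|$, and let $0<\delta\le\frac12$. Assume that*
$$\sum_j\zeta_j\mathcal L_jV\ne0\quad\text{whenever }\zeta\in\mathbb R^n\setminus\{0\},\ V\in\Gamma,\ |V|=1,\ \ell(V)\ge\delta.\tag{3.1}$$
*Then there is a constant $c$ with the following property. Let $0<\alpha\le\frac12$, $\Lambda>0$ and $g(\rho)=\rho^\alpha/(\rho^\alpha+\Lambda^\alpha)$. If $V\in L^1(\mathbb T;\Gamma)$ satisfies $\sum_j\mathcal L_j\partial_jV=0$ and its last component equals $1$, then*
$$\int_{\mathbb T}\big(\ell(V)-2\delta|V|\big)\,g(|V|)\le c\,\alpha\|V\|_{L^1}+\Lambda^{-\alpha}\|V\|_{L^1}^{1+\alpha}.\tag{3.2}$$

*Proof.* For $V\neq 0$ write $V=\rho\omega$ with $\rho=|V|$, and set
$$\Phi(V)=(\ell(V)-2\delta\rho)\,g(\rho)-c\alpha\rho .$$
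Put $\gamma=\rho g'=\alpha g(1-g)$, so that $0<\gamma\le\alpha$. Then $\rho^2g''=(\sigma-1)\gamma$, where $\sigma=\alpha(1-2g)\in[-\frac12,\frac12]$. The function $\Phi$ is Lipschitz, and smooth away from $0$. For $H=h\omega+H^\perp$ with $H^\perp\perp\omega$, differentiation gives
$$\rho\,D^2\Phi(V)[H,H]=\gamma(1+\sigma)(\ell(\omega)-2\delta)h^2+2\gamma h\,\ell(H^\perp)+\big(\gamma\ell(\omega)-2\delta(g+\gamma)-c\alpha\big)|H^\perp|^2 .$$

We claim that if $c$ is large, independently of $\alpha$ and $\Lambda$, then
$$\sum_jD^2\Phi(V)[H_j,H_j]\le0\quad\text{whenever }V\in\Gamma\setminus\{0\}\text{ and }\sum_j\mathcal L_jH_j=0.\tag{3.3}$$
Write $H_j=h_j\omega+H_j^\perp$, and let $a=(\sum h_j^2)^{1/2}$ and $b=(\sum|H_j^\perp|^2)^{1/2}$. Since $\gamma\le\alpha$, the sum in (3.3) is at most $\gamma/\rho$ times
$$X=(1+\sigma)(\ell(\omega)-2\delta)a^2+2ab+(1-c)b^2 .$$

If $\ell(\omega)\le\delta$, then
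$$X\le-\tfrac\delta2a^2+2ab+(1-c)b^2\le(2/\delta+1-c)\,b^2 .$$

If $\ell(\omega)\ge\delta$, we use the identity $\sum h_j\mathcal L_j\omega=-\sum\mathcal L_jH_j^\perp$. By (3.1) and compactness, its left side has norm at least a fixed positive multiple of $a$. Hence $a\le c_1b$ for a fixed $c_1$, and
$$X\le(2c_1^2+2c_1+1-c)\,b^2 .$$
This proves (3.3).

Let $V_s$, $s>0$, be the heat flow of $V$ on $\mathbb T$, taken in all $n$ variables. It is smooth, takes values in $\Gamma$, and satisfies the same differential constraint. It never vanishes, since its last component is $1$. By (3.3),
$$\frac d{ds}\int_{\mathbb T}\Phi(V_s)=-\sum_j\int_{\mathbb T}D^2\Phi(V_s)[\partial_jV_s,\partial_jV_s]\ge0 .$$
In $L^1$, the field $V_s$ tends to $V$ as $s\to0$, and to the mean $\overline V$ as $s\to\infty$. Therefore
$$\int_{\mathbb T}\Phi(V)\le\Phi(\overline V)\le\Lambda^{-\alpha}|\overline V|^{1+\alpha},$$
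which gives (3.2). ∎

## 4. Proof of Theorem 3

Define the closed convex cone
$$\Gamma_0=\Big\{(M+P\eta,\,P):\ M=M^{\mathsf T}\ge0,\ \ 2P\le M_{00}-\sum_{j\ge1}M_{jj}\Big\}\subset\mathbb R^{n\times n}\times\mathbb R .$$
Since $W_k\ge0$, the pair $(S_k,P_k)$ takes values in $\Gamma_0$.

**Lemma 5.** *If $(S,P)\in\Gamma_0$ and $P>0$, then $S$ is positive definite.*

*Proof.* Put $a=M_{00}^{1/2}$ and $b=(\sum_{j\ge1}M_{jj})^{1/2}$, so that $0<2P\le a^2-b^2$. Let $\zeta=(\tau,\zeta')\ne0$, where we may assume $\tau\ge0$, and let $s=|\zeta'|$. Then
$$\zeta\cdot S\zeta=\zeta\cdot M\zeta-P(\tau^2-s^2).$$
This is positive if $s>\tau$. If $s\le\tau$, the triangle inequality for the seminorm $(\zeta\cdot M\zeta)^{1/2}$ gives $(\zeta\cdot M\zeta)^{1/2}\ge a\tau-bs>0$. Moreover,
$$(a\tau-bs)^2=(a^2-b^2)(\tau^2-s^2)+(as-b\tau)^2\ge2P(\tau^2-s^2).$$
Hence $\zeta\cdot S\zeta\ge\frac12(a\tau-bs)^2>0$. ∎

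### Proof of (2.5)

By a partition of unity, we may assume that $\varphi$ is supported in an open unit cube. We identify this cube with $\mathbb T$ and intersect $E_k$ with it.

The fields $\operatorname{div}(\varphi S_k)$ are bounded in $L^1(\mathbb T)$ and have mean zero. Convolve their components with the gradient of the Green function of $\mathbb T$, which lies in $L^p$ for $1<p<n/(n-1)$. This gives matrix fields $B_k$, bounded in $L^p$, with
$$\operatorname{div}B_k=\operatorname{div}(\varphi S_k).$$

Fix $\delta\in(0,\frac12]$. By Lemma 5 and compactness, there is $\kappa>0$ such that $\zeta\cdot S\zeta\ge2\kappa|\zeta|^2$ whenever $(S,P)\in\Gamma_0$, $|(S,P)|\le1$ and $P\ge\delta$. We apply Lemma 4 with
$$\Gamma=\Gamma_0\times\mathbb R^{n\times n}\times\mathbb R,\qquad V=(S,P,B,s),\qquad \ell(V)=P,$$
and with $\mathcal L_jV$ the $j$-th column of $S-\kappa B$. If $V\in\Gamma$, $|V|=1$ and $\ell(V)\ge\delta$, then $\zeta\cdot(S-\kappa B)\zeta\ge\kappa|\zeta|^2$. So (3.1) holds.

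The fields
$$V_k=(\varphi S_k,\ \varphi P_k,\ B_k/\kappa,\ 1)$$
satisfy the hypotheses of the lemma. Their norms $\rho_k=|V_k|$ satisfy
$$\rho_k\le c_n\varphi e_k+|B_k|/\kappa+1,\tag{4.1}$$
where $c_n$ depends only on $n$. Thus $R:=\sup_k\|\rho_k\|_{L^1}$ is finite, and $\rho_k\mathbf 1_{\mathbb T\setminus E_k}$ is equi-integrable.

We have $|\varphi P_k-2\delta\rho_k|\le2\rho_k$ and $1-g(\rho)\le\Lambda^\alpha\rho^{-\alpha}$. Hence (3.2) gives
$$\int_{E_k}(\varphi P_k-2\delta\rho_k)\le c\alpha R+\Lambda^{-\alpha}R^{1+\alpha}+2\int_{\mathbb T\setminus E_k}\rho_k\,g(\rho_k)+2\Lambda^\alpha\int_{E_k}\rho_k^{1-\alpha}.$$

We now take three limits in turn.

* As $k\to\infty$, the last term tends to zero, since it is at most $2\Lambda^\alpha R^{1-\alpha}|E_k|^\alpha$.
* As $\Lambda\to\infty$, the second term tends to zero. So does the third, uniformly in $k$, by equi-integrability.
* As $\alpha\to0$, the first term tends to zero.

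Using (4.1) and the $L^p$ bound on $B_k$, we obtain
$$\limsup_k\int_{E_k}\varphi P_k\le2\delta\limsup_k\int_{E_k}\rho_k\le2\delta\,c_n\sup_k\int_U\varphi e_k .$$
Since $\delta$ is arbitrary, (2.5) follows.

### Proof of (2.4)

We use the div–curl lemma of Conti, Dolzmann and Müller [12], in the following form:

> On a ball, let $a_k\rightharpoonup a$ and $b_k\rightharpoonup b$ in $L^2$. Suppose that $\operatorname{div}a_k$ and $\operatorname{curl}b_k$ are precompact in $(W_0^{1,\infty})^*$, and that $a_k\cdot b_k$ is equi-integrable. Then $a_k\cdot b_k\to a\cdot b$ in distributions.

On a ball compactly contained in $U$, and for each component $u_k^i$, take
$$b_k=\partial u_k^i,\qquad a_k=-\mathbf 1_{U\setminus E_k}\,\eta b_k .$$
Then $\operatorname{curl}b_k=0$, and $a_k\cdot b_k=\mathbf 1_{U\setminus E_k}Q(u_k^i)$ is equi-integrable. Since $\mathbf 1_{E_k}b_k\to0$ in $L^1$, we have $a_k\rightharpoonup-\eta\,\partial u^i$. Finally,
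$$\operatorname{div}a_k=\Box u_k^i+\operatorname{div}(\mathbf 1_{E_k}\eta b_k).$$
The last term tends to zero in $(W_0^{1,\infty})^*$. The first is bounded in $L^1$, which embeds compactly in $(W_0^{1,\infty})^*$ by the Arzelà–Ascoli theorem. The lemma applies, and summing over $i$ gives (2.4). ∎

## 5. Proof of Theorem 1

### Step 1. Penalization

Let $\Pi_z$ be the projection onto $C(z)$, and let $J_k=(\mathrm{id}+k^{-1}\partial F)^{-1}$. Define
$$W^k(z,y)=\tfrac k2|y-\Pi_zy|^2+\tfrac k2|y-J_ky|^2+F(J_ky).$$
We use the standard properties of Moreau envelopes. The functions $W^k$ are convex and $C^1$ in $y$, and increase to $W$. Their gradients
$$\nabla_yW^k=k(y-\Pi_zy)+k(y-J_ky)$$
are $2k$-Lipschitz in $y$. The first summand lies in $N_{C(z)}(\Pi_zy)$ and the second in $\partial F(J_ky)$. Also $|J_ky|\le|y|$.

We have $|\Pi_z0|\le|u_0(x)|$ if $C$ does not depend on $t$, and $|\Pi_z0|\le|u_0(x)|+LT$ in general. So $\nabla_yW^k(\cdot,0)\in L^2(U)$. Picard iteration gives a solution $u_k\in C([0,T];H_0^1)\cap C^1([0,T];L^2)$ of
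$$\Box u_k+\xi_k=f_k,\qquad u_k(0)=u_0,\quad\partial_tu_k(0)=u_1,$$
where $f_k=f(z,u_k)$ and
$$\xi_k=\xi_k'+\xi_k'',\qquad \xi_k'=k(u_k-\Pi_zu_k),\qquad \xi_k''=k(u_k-y_k),\qquad y_k=J_ku_k .$$
For $w\in\mathcal V$ with $w(T)=0$, we have
$$\int_U\xi_k\cdot w=\Xi_k(w):=\int_U\big[Q(u_k,w)+f_k\cdot w\big]+\int_\Omega u_1\cdot w(0).\tag{5.1}$$

Put $W_k(z)=W^k(z,u_k(z))$. By (A1), $\operatorname{dist}(y,C(z))$ is $L$-Lipschitz in $z$. Differentiating along almost every coordinate line gives $W_k\in W^{1,1}_{\rm loc}$ and
$$|\partial_iW_k-\xi_k\cdot\partial_iu_k|\le L|\xi_k'|.\tag{5.2}$$
For $i=0$, the left side vanishes if $C$ does not depend on $t$.

### Step 2. The energy bound

Let $\mathcal E_k(t)=\int_\Omega[\frac12|\partial u_k|^2+W_k](t)\,dx$. The linear energy identity and (5.2) give
$$\mathcal E_k(t)\le\mathcal E_0+\int_0^t\!\!\int_\Omega f_k\cdot\partial_tu_k+L\int_0^t\!\!\int_\Omega|\xi_k'|.\tag{5.3}$$
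The last term is absent if $C$ does not depend on $t$. We also have $\|u_k(t)\|_{L^2}^2\le c+c\int_0^t\mathcal E_k$. From now on, $c$ denotes constants independent of $k$.

If $C$ depends on $t$, then (A4) and convexity give $\xi_k'\cdot(u_k-b)\ge r_0|\xi_k'|$ and $\xi_k''\cdot(u_k-b)\ge-F(b)$. Multiply the equation by $u_k-b$ and integrate over $(0,t)\times\Omega$. This yields
$$L\int_0^t\!\!\int_\Omega|\xi_k'|\le c+c\int_0^t\mathcal E_k+c\,\|\partial_tu_k(t)\|_{L^2}\|u_k(t)-b(t)\|_{L^2}\le\tfrac12\mathcal E_k(t)+c+c\int_0^t\mathcal E_k .$$
In both cases, Gronwall's lemma gives
$$\sup_{k,t}\big(\mathcal E_k(t)+\|u_k(t)\|_{L^2}\big)<\infty.\tag{5.4}$$

Pass to a subsequence along which $u_k\to u$ weakly-$*$ in $L^\infty(0,T;H^1_0)\cap W^{1,\infty}(0,T;L^2)$, almost everywhere, and in $L^2$ on compact subsets of $[0,T]\times\Omega$. Then $u(0)=u_0$. Since $\|u_k-y_k\|_{L^2}^2\le c/k$, we may assume that $y_k\to u$ a.e.

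For $k\ge j$ we have $W^k\ge W^j$, so $\liminf W_k\ge W(\cdot,u)$ a.e. By Fatou's lemma, $W(\cdot,u)\in L^1(U)$.

Under the hypotheses of part 2, $f_k\to f(\cdot,u)$ in $L^2(U)$. Integrate (5.3) against a nonnegative test function of $t$ and use lower semicontinuity. This proves part 2.

### Step 3. The hypotheses of Theorem 3

By (A1) and (A2), each point of $[0,T)\times\Omega$ has a relatively open cylindrical neighbourhood $O$ for which there are $a\in\mathbb R^N$ and $r>0$ with
$$\overline B(a,r)\subset D\cap C(z)\qquad\text{for all }z\in O.$$
Here we use that a closed convex set within Hausdorff distance $r$ of a set containing $\overline B(a,2r)$ contains $\overline B(a,r)$. Call such a neighbourhood *good*. On $O$, convexity gives
$$r\big(|\xi_k'|+|\xi_k''|\big)\le\xi_k\cdot(u_k-a)+\max_{\overline B(a,r)}F .$$
Take $w=\varphi(u_k-a)$ in (5.1), with $0\le\varphi\in C_c^\infty(O)$. By (5.4), the sequences $\xi_k'$ and $\xi_k''$ are bounded in $L^1_{\rm loc}$. Hence so is $\Box u_k$.

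Since $u_k\in H^1$ and $\Box u_k\in L^2$, mollification justifies the identity
$$(\operatorname{div}S_k)_i=-\eta_{ii}\big(\Box u_k\cdot\partial_iu_k+\partial_iW_k\big).$$
By (5.2), its absolute value is at most $|f_k||\partial u_k|+L|\xi_k'|$, which is bounded in $L^1_{\rm loc}$.

So Theorem 3 applies. Along a further subsequence, choose concentration sets with $\mathbf 1_{E_k}\to0$ a.e. By (5.4), $\int_{\{t<\varepsilon\}}e_k\le c\varepsilon$. Therefore (2.4) and (2.5) hold for all $0\le\varphi\in C_c^\infty([0,T)\times\Omega)$.

### Step 4. The local variational inequality

We claim that
$$\Xi\big(\varphi(v-u)\big)\le\int_U\varphi\,\big(F(v)-F(u)\big)\tag{5.5}$$
for all $0\le\varphi\in C_c^\infty([0,T)\times\Omega)$ and all $v\in\mathcal V$ with $W(\cdot,v)\in L^1(U)$. Both sides are linear in $\varphi$, so we may assume that $\varphi$ is supported in a good set $O$.

We first prove (5.5) for $v\in H^1(O)$ with $v(z)\in C(z)\cap K$ a.e., where $K\subset D$ is compact. Since $\xi_k'\cdot(\Pi_zu_k-v)\ge0$, we have
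$$\xi_k\cdot(u_k-v)\ge k|u_k-\Pi_zu_k|^2+k|u_k-y_k|^2+\xi_k''\cdot(y_k-v).$$
Recall that $\xi_k''\in\partial F(y_k)$. The subgradient inequality and (2.2) give, respectively,
$$\xi_k\cdot(u_k-v)\ge F(y_k)-F(v),\qquad \xi_k\cdot(u_k-v)\ge2W_k-c_K(1+|u_k|^2).$$

Take $w=\varphi(u_k-v)$ in (5.1). This gives
$$\int_U\varphi\,\xi_k\cdot(u_k-v)=\int_U\varphi\,Q(u_k)+R_k,\qquad R_k\to\Xi\big(\varphi(u-v)\big)-\int_U\varphi\,Q(u).$$
The convergence holds because each term of $R_k$ has at most one factor that converges only weakly. Use the first lower bound on $U\setminus E_k$ and the second on $E_k$:
$$\int_{U\setminus E_k}\varphi\big(F(y_k)-F(v)\big)-c_K\int_{E_k}\varphi(1+|u_k|^2)\le\int_{U\setminus E_k}\varphi\,Q(u_k)+\int_{E_k}\varphi\big(Q(u_k)-2W_k\big)+R_k .$$
The second integral on the left tends to zero, since $u_k$ converges in $L^2$ on $\operatorname{supp}\varphi$. Apply Fatou's lemma on the left, and (2.4) and (2.5) on the right. We get
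$$\int_U\varphi\,(F(u)-F(v))\le\Xi(\varphi(u-v)),$$
which is (5.5).

For general $v$, let $a$ be the point associated with $O$, and put
$$v_j=a+\lambda_j(v-a),\qquad\lambda_j=(1-1/j)\min\{1,\,j/|v-a|\}.$$
Then $v_j(z)\in C(z)$ on $O$, and $v_j$ takes values in a compact subset of $D$. Moreover $v_j\rightharpoonup v$ in $H^1(O)$, and $F(v_j)\le\lambda_jF(v)+(1-\lambda_j)F(a)$. So (5.5) for $v_j$ implies (5.5) for $v$.

### Step 5. The global variational inequality

Let $w\in\mathcal V$ with $w(T)=0$. We may assume that $W(\cdot,u+w)\in L^1(U)$, since otherwise (2.3) is trivial.

The function $|w|$ is a limit, in $H^1(U)$ and a.e., of functions in $C_c^\infty([0,T)\times\Omega)$. Let $\chi_j$ be their positive parts. Put $w_j=\lambda_jw$, where now $\lambda_j=\min\{1,\chi_j/|w|\}$, and $\lambda_j=1$ where $w=0$.

The function $w_j$ is the projection of $w$ onto the ball of radius $\chi_j$, so it is a Lipschitz function of $(w,\chi_j)$. Hence $w_j$ is bounded in $\mathcal V$, has compact support in $[0,T)\times\Omega$, and converges weakly to $w$.

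Apply (5.5) with $v=u+w_j$ and with $\varphi=1$ on $\operatorname{supp}w_j$. By convexity,
$$\Xi(w_j)\le\int_U\lambda_j\big[W(z,u+w)-W(z,u)\big].$$
Letting $j\to\infty$ gives (2.3). Thus $u$ is a weak solution.

### Step 6. The reaction measure

By Step 3, $\xi=\lim\xi_k$ is a Radon measure on $U$. It also belongs to $H^{-1}(U)$. We use two standard facts:

* the total variation of such a measure vanishes on sets of zero $H^1$-capacity [9, 16];
* an $H^1$ function has Lebesgue points outside a set of zero capacity [1, §6.2].

Thus $\tilde u$ exists $|\xi|$-a.e. At each Lebesgue point, $\tilde u(z)\in C(z)\cap\overline D$.

Fix $a\in D\cap\mathbb Q^N$. The set $O_a=\{z\in U:a\in\operatorname{int}C(z)\}$ is open. Let $\varphi\in C_c^\infty(O_a)$ with $0\le\varphi\le1$, and put
$$w=\varphi\,\frac{a-u}{1+|a-u|}.$$
The mollifications of $w$ are uniformly bounded. They converge in $H^1$ and at every Lebesgue point of $u$. Hence $\Xi(w)=\int\tilde w\cdot d\xi$. By (2.3) and convexity,
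$$\int\varphi\,\frac{a-\tilde u}{1+|a-\tilde u|}\cdot d\xi\le\int\varphi\,\frac{F(a)-F(u)}{1+|a-u|}\,dz .$$
This is an inequality between measures on $O_a$. Its absolutely continuous and singular parts give
$$\xi^a\cdot(a-u)\le F(a)-F(u)\quad\text{a.e. in }O_a,\qquad\nu\cdot(a-\tilde u)\le0\quad|\xi^s|\text{-a.e. in }O_a .$$

Discard the exceptional sets for all rational $a$. At each remaining $z$, the corresponding inequality extends by continuity to all $a\in D\cap\operatorname{int}C(z)$. It then extends to all $a\in C(z)\cap\overline D$, by approaching $a$ along a segment from an interior point and using the convexity of $F$. This proves part 1. ∎

## 6. Proof of Theorem 2

The construction of $u_k$ and Step 2 do not use any regularity of $C$ in $x$. They now give $\xi_k=-\mu_k$, with $\mu_k=k(\psi-u_k)^+\ge0$. By Step 5, it suffices to prove
$$\Xi\big(\varphi(v-u)\big)\le0\tag{6.1}$$
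for $v\in\mathcal V$ with $v\ge\psi$, and for $0\le\varphi\in C_c^\infty([0,T)\times\Omega)$.

**A truncated fundamental solution.** For $d\le3$, the forward fundamental solution $G$ of $\Box$ is a nonnegative measure supported in $\{|x|\le t\}$. Its spatial Fourier transform is $\sin(t|\zeta|)/|\zeta|$ for $t>0$.

Choose $\theta\in C_c^\infty(-1,1)$ with $0\le\theta\le1$ and $\theta=1$ near $0$. Put $G_\varepsilon=\theta(t/\varepsilon)G$ for $0<\varepsilon<1$. The spatial Fourier transforms of $G_\varepsilon$ and $\partial G_\varepsilon$ are uniformly bounded and vanish outside $0\le t\le\varepsilon$. Hence
$$\|G_\varepsilon*h\|_{H^1(\mathbb R^n)}\le c\varepsilon\|h\|_{L^2(\mathbb R^n)}.\tag{6.2}$$

We have $\Box G_\varepsilon=\delta_0-Z_\varepsilon$, where $\widehat{Z_\varepsilon}(\tau,\zeta)=m(\varepsilon\tau,\varepsilon\zeta)$ and
$$m(\tau,\zeta)=-\int_0^\infty e^{-i\tau t}\Big(2\theta'(t)\cos(t|\zeta|)+\theta''(t)\frac{\sin(t|\zeta|)}{|\zeta|}\Big)dt .$$
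The function $m$ is continuous, with $m(0)=1$. Integration by parts, performed separately for $|\zeta|\le1$ and $|\zeta|\ge1$, gives
$$|m(\tau,\zeta)|\le \frac{c}{1+\big||\tau|-|\zeta|\big|}.$$
Therefore, for $h\in H^1(\mathbb R^n)$,
$$\|Z_\varepsilon*h\|_{H^1}\le c\|h\|_{H^1},\qquad\|\Box(Z_\varepsilon*h)\|_{L^2}\le\frac c\varepsilon\|h\|_{H^1},\qquad Z_\varepsilon*h\xrightarrow[\varepsilon\to0]{}h\ \text{ in }H^1.\tag{6.3}$$

**Test functions supported in $U$.** Suppose first that $\varphi\in C_c^\infty(U)$. Choose $\chi\in C_c^\infty(U)$ equal to $1$ near $\operatorname{supp}\varphi$. Put
$$w_k=Z_\varepsilon*(\chi u_k),\qquad r_k=G_\varepsilon*(\chi f_k).$$
We have $\chi u_k-w_k=G_\varepsilon*\Box(\chi u_k)$. For small $\varepsilon$, it follows that
$$u_k-w_k-r_k=G_\varepsilon*\mu_k\ge0\qquad\text{on }\operatorname{supp}\varphi .$$
Where $\mu_k>0$, we have $u_k<\psi\le v$. Hence $\varphi\mu_k(v-w_k-r_k)\ge0$, and (5.1) gives
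$$\Xi_k\big(\varphi(v-w_k-r_k)\big)\le0 .$$

Let $k\to\infty$ with $\varepsilon$ fixed. By (6.2), $r_k$ converges strongly in $H^1$. The only product of two weakly converging factors is
$$\int_UQ(u_k,\varphi w_k)=-\int_Uu_k\,\Box(\varphi w_k).$$
It passes to the limit, because $\Box(\varphi w_k)$ is bounded in $L^2$ by (6.3) and $u_k$ converges strongly in $L^2_{\rm loc}$. Thus
$$\Xi\Big(\varphi\big(v-Z_\varepsilon*(\chi u)-G_\varepsilon*(\chi f(\cdot,u))\big)\Big)\le0 .$$
Letting $\varepsilon\to0$ and using (6.2) and (6.3) gives (6.1).

**General test functions.** Write $\varphi=\varphi_1+\varphi_2$ with $\varphi_2=\theta(t/\varepsilon)\varphi$. Inequality (6.1) holds for $\varphi_1$. For $\varphi_2$, we have $\Xi_k(\varphi_2(v-u_k))\le0$. Every term of this expression passes to the limit except possibly $\int\varphi_2Q(u_k)$. By (5.4), this term and $\int\varphi_2Q(u)$ are both $O(\varepsilon)$.

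Hence $\Xi(\varphi(v-u))\le c\varepsilon$ for every $\varepsilon\in(0,1)$, which proves (6.1). ∎

## 7. What is not proved

Inclusion (2.1) contains no impact law, and without one uniqueness fails already for a point mass hitting a wall. For fixed constraints, the solutions constructed here satisfy an energy inequality. I do not prove that they conserve energy, a question raised in [6].

The convexity of $C(z)$ is essential in Step 4. General prox-regular sets include compact submanifolds, for which (2.1) becomes the wave map equation. The argument also does not cover the Signorini problem of elastodynamics, because Lemma 5 uses the fact that there is a single wave speed.
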